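\documentclass[11pt,letterpaper]{amsart}

\title{Cuts of Cayley graphs and uniqueness of the infinite cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm,enumitem,url,hyperref}
\usepackage[margin=30truemm]{geometry}

\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nta}[thm]{Notation}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

\begin{document}

\begin{abstract}
We prove that Bernoulli percolation on a one-ended finitely generated group satisfies $p_u<1$ provided that the group has no infinite locally finite subgroup. Thus a question of Benjamini and Schramm, recently answered negatively for general groups, has a positive answer for all torsion-free groups. We also prove $p_u<1$ for all infinite finitely generated torsion groups. The proofs combine a multi-scale Peierls estimate with a chain condition on modules generated by cuts.
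\end{abstract}

\maketitle

\section{Introduction}\label{sintro}

\subsection{Uniqueness of the infinite cluster}

\subsubsection*{Accessibility and torsion}

A finitely generated group is \textit{accessible} if it is the fundamental group of a finite graph of groups with finite edge groups and with vertex groups that are finite or one-ended. Finitely presented groups are accessible \cite{Dun1}, but finitely generated groups need not be \cite{Dun2}. The failure is caused by torsion. Linnell \cite{Lin} proves accessibility when the finite subgroups have bounded order, and Dunwoody weakens this hypothesis as follows. Recall that a group is \textit{locally finite} if all its finitely generated subgroups are finite.

\begin{thm}[\cite{Dun3}]\label{dunwoody}
A finitely generated group with no infinite locally finite subgroup is accessible.
\end{thm}

\subsubsection*{Percolation}

Let $G$ be a connected locally finite graph. In \textit{Bernoulli bond percolation} with parameter $p$, the edges of $G$ are independently open with probability $p$ and closed otherwise. A \textit{cluster} is a component of the graph obtained by deleting the closed edges. \textit{Site percolation} is defined in the same way with vertices in place of edges. The \textit{uniqueness threshold} $p_u(G)$ is the infimum of the parameters for which there is almost surely exactly one infinite cluster.

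A quasi-transitive graph with more than one end has $p_u=1$. Benjamini and Schramm \cite[Question 3]{BS} ask whether every one-ended quasi-transitive graph has $p_u<1$. Babson and Benjamini \cite{BB} prove this for Cayley graphs of finitely presented groups (see also \cite{Tim}). Without finite presentation, it is known under various additional hypotheses. These include amenability \cite{BK,DGRSY}, property (T) and certain wreath product structures \cite{LS}, large internal isoperimetric dimension \cite{HT}, and the existence of an amenable $wq$-normal subgroup of exponential growth \cite{HP}. The introduction of \cite{HP} contains a survey. On the other hand, the recent preprint \cite{One} constructs a one-ended Cayley graph with $p_u=1$.

This leaves the problem of finding the groups for which the answer is positive. As far as we know, it has been open even for torsion-free groups. We show that, as with accessibility, a failure must come from an infinite locally finite subgroup. The proof does not use independence, so we work with the following class of models.

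\begin{dfn}
A \textit{percolation} on $G$ is a random partition of the edges into open and closed ones. It is $\varepsilon$-\textit{sparse} if for every finite set $c$ of edges, the probability that all edges of $c$ are closed is at most $\varepsilon^{|c|}$.
\end{dfn}

\begin{thmA}[Theorem \ref{main1}]\label{thmA}
Let $\Gamma$ be a finitely generated group with no infinite locally finite subgroup, and let $G$ be a connected graph with bounded degrees which is quasi-isometric to $\Gamma$. Then there exists $\varepsilon>0$ such that every $\varepsilon$-sparse percolation on $G$ almost surely has the following properties:
\begin{enumerate}
    \item Any two distinct clusters are separated in $G$ by a finite set of closed edges.
    \item If $\Gamma$ is one-ended, then there is exactly one infinite cluster.
\end{enumerate}
In particular, if $\Gamma$ is one-ended, then $p_u(G)<1$ for both bond and site percolation.
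\end{thmA}

The hypothesis holds if $\Gamma$ is torsion-free, and more generally if its finite subgroups have bounded order. Thus a Cayley graph of an infinite torsion-free group has $p_u<1$ if and only if it is one-ended. By \cite{One}, the hypothesis cannot be omitted.

\subsubsection*{Local cuts}

The proof for finitely presented groups rests on the fact that one can recognize the boundary of a set of vertices by looking at cycles of bounded length. We measure the failure of this fact as follows.

\begin{dfn}\label{localcut}
For an integer $r\geq 1$, an $r$-\textit{local cut} of $G$ is a finite set of edges which is crossed an even number of times by every closed walk of length at most $r$, and an odd number of times by some closed walk. Let $k_G(r)\in\{1,2,\ldots,\infty\}$ be the infimum of the sizes of the $r$-local cuts, and set
\begin{equation*}
    \kappa(G)=\sum_{r=1}^\infty\frac{\log(1+1/r)}{k_G(r)}.
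\end{equation*}
Here and below, $1/\infty=0$.
\end{dfn}

The proof of Theorem \ref{thmA} has three steps. First, the condition $\kappa(G)<\infty$ suffices for a Peierls argument (Proposition \ref{peierls}). This condition is weak: it holds as soon as $k_G(r)$ grows like $(\log r)^2$. Second, if it fails, then there are $r$-local cuts whose diameter is small compared with $r$. For a Cayley graph of $\Gamma$, these lift to actual cuts of the group $\Gamma_r$ defined by the relations of length at most $r$ (Proposition \ref{lifting}). Third, if such cuts exist for arbitrarily large $r$, then their structure trees yield an unbounded ascending chain of finite subgroups of $\Gamma$ (Proposition \ref{nonew}).

The third step shares its view of cuts with Ishikura's work on Borel graphs \cite{Ish}, which builds on Dunwoody's cohomological approach to accessibility. There, cuts are regarded as generators of a module, and a finiteness property of the module gives uniform control of all cuts by structure trees. Here we work with all the groups $\Gamma_r$ simultaneously. The cuts of a structure tree of $\Gamma_r$ generate a submodule of a fixed Hilbert $\Gamma$-module, and the finiteness property that we use is a descending chain condition on such submodules.

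\begin{rmk}
The use of parity along short cycles in percolation comes from \cite{BB,Tim}. Proposition \ref{nonew} is related to a theorem of Delzant, based on work of Scott, that a finitely generated freely indecomposable group has a finitely presented cover for which all intermediate quotients are freely indecomposable (see \cite{Swa}, and \cite{Gui} for an extension). Ascending chains of edge groups also appear in the proof of Theorem \ref{dunwoody}, and the use of the group von Neumann algebra to bound splittings is due to Linnell \cite{Lin}.
\end{rmk}

\subsection{Graphs with one-ended local covers}

The first two steps do not involve a group. Following \cite{DJKK}, the $r$-\textit{local cover} $G_r$ of a graph $G$ is the largest covering of $G$ in which closed walks of length at most $r$ lift to closed walks (see Definition \ref{cover}).

\begin{thmA}[Theorem \ref{main2}]\label{thmB}
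Let $G$ be a one-ended quasi-transitive graph such that $G_r$ is one-ended for all sufficiently large $r$. Then there exists $\varepsilon>0$ such that every $\varepsilon$-sparse percolation on $G$ almost surely has exactly one infinite cluster. In particular, $p_u(G)<1$ for both bond and site percolation.
\end{thmA}

The theorem of Babson and Benjamini corresponds to the case where $G_r=G$ for some $r$.

\subsubsection*{An application}

A group has \textit{property} (FA) if each of its actions on a tree without inversions fixes a vertex.

\begin{cor}\label{torsion}
Let $\Gamma$ be an infinite quotient of a finitely presented group with property \textup{(FA)}. Then every Cayley graph of $\Gamma$ has $p_u<1$. In particular, this holds for every infinite finitely generated torsion group.
\end{cor}

Consequently, a one-ended group with $p_u=1$ must contain both an infinite locally finite subgroup and an element of infinite order.

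\begin{rmk}
We do not obtain a characterization of the groups with $p_u<1$. For instance, the lamplighter group $(\mathbb{Z}/2\mathbb{Z})\wr\mathbb{Z}$ has $p_u<1$ but is covered by neither Theorem \ref{thmA} nor Corollary \ref{torsion}.
\end{rmk}

\subsection{Outline of the paper}

Section \ref{spre} fixes terminology and states the results on trees and on von Neumann dimension that we quote.\par
Section \ref{sloc} contains the Peierls estimate and the lifting of local cuts. It applies to general graphs.\par
Section \ref{sspl} studies the actions on trees of the groups $\Gamma_r$ and the modules associated with them.\par
Section \ref{sproof} deduces Theorems \ref{thmA} and \ref{thmB} and Corollary \ref{torsion}.

\section{Preliminaries}\label{spre}

\subsection{Terminology of graph theory}

Graphs are simplicial, connected and locally finite, except that the trees on which groups act need not be locally finite and their quotients need not be simplicial. The vertex set and the edge set of $G$ are denoted by $VG$ and $EG$, and the path metric by $d_G$. Cayley graphs are taken with respect to finite symmetric generating sets not containing the identity. The symmetric difference of sets is written as a sum.

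\begin{dfn}
For $A\subset VG$, let $\delta A$ be the set of edges with exactly one endpoint in $A$.
\begin{itemize}
    \item A set of the form $\delta A$ is a \textit{coboundary}. A minimal non-empty coboundary is a \textit{bond}. Bonds may be infinite.
    \item A \textit{cut} is a non-empty proper subset $A\subset VG$ such that $\delta A$ is finite.
    \item An infinite graph is \textit{one-ended} if every cut is finite or has finite complement. Equivalently, the deletion of any finite set of vertices leaves exactly one infinite component.
    \item A \textit{quasi-geodesic} is a walk $(x_i)_{i\in\mathbb{Z}}$ for which there is $l\geq1$ with $d_G(x_i,x_j)\geq |i-j|/l-l$ for all $i,j$.
\end{itemize}
\end{dfn}

If $A$ and $VG\setminus A$ are non-empty and connected, then $\delta A$ is a bond. Indeed, if $\delta B\subset\delta A$, then the indicator function of $B$ is constant on each of these two sets.

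\begin{nta}
For $c\subset EG$ and a finite walk $\gamma$, let $\langle c,\gamma\rangle\in\mathbb{Z}/2\mathbb{Z}$ be the parity of the number of steps of $\gamma$ that belong to $c$. Let $\rho(c)\in\{3,4,\ldots,\infty\}$ be the infimum of the lengths of the closed walks $\gamma$ with $\langle c,\gamma\rangle=1$.
\end{nta}

The set $c$ is a coboundary if and only if $\rho(c)=\infty$, and we have
\begin{equation}\label{ultra}
    \rho(c+c')\geq\min\{\rho(c),\rho(c')\}.
\end{equation}
A finite set $c$ is an $r$-local cut if and only if $r<\rho(c)<\infty$. In particular, $k_G$ is non-decreasing.

\begin{dfn}\label{cover}
The $r$-\textit{local cover} $\pi:G_r\to G$ is the covering associated with the normal subgroup of $\pi_1(G)$ generated by the loops $\alpha\gamma\alpha^{-1}$, where $\alpha$ is a walk from the base point and $\gamma$ is a closed walk of length at most $r$.
\end{dfn}

Every lift of a closed walk of length at most $r$ is closed, and every closed walk in $G_r$ is a sum modulo $2$ of such lifts. Hence:
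\begin{enumerate}
    \item[(C1)] Distinct vertices of $G_r$ with the same image in $G$ are at distance greater than $r$.
    \item[(C2)] Every $c\subset EG_r$ with $\rho(c)>r$ is a coboundary.
\end{enumerate}

For a finite set $c$ of edges or vertices of $G_r$, let $\pi_*c$ be the set of edges or vertices of $G$ with an odd number of preimages in $c$. The map $\pi_*$ is additive.

\begin{dfn}
A cut $A$ of $G_r$ is \textit{new} if $\pi_*\delta A$ is not a coboundary of $G$.
\end{dfn}

\begin{rmk}\label{newinfinite}
We have $\pi_*\delta\{x\}=\delta\{\pi(x)\}$ for every vertex $x$, and so $\pi_*\delta A=\delta\pi_*A$ for every finite $A$. Therefore a new cut and its complement are both infinite.
\end{rmk}

\begin{exm}\label{bernoulli}
Bernoulli bond percolation with parameter $p$ is $(1-p)$-sparse. For site percolation, declare an edge closed if it has a closed endpoint. This does not change the infinite clusters. If the degrees are at most $d$, then any $n$ edges include at least $n/(2d)$ pairwise disjoint ones. Thus for $p\geq1/2$ the resulting percolation is $(2-2p)^{1/(2d)}$-sparse.
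\end{exm}

\subsection{Groups acting on trees}

For a group $\Lambda$, a $\Lambda$-\textit{tree} is a tree with an action of $\Lambda$ without inversions. It is \textit{cocompact} if there are finitely many orbits of edges. We write $[x,y]$ for the geodesic between vertices $x$ and $y$. We fix an invariant orientation, and write $t^-$ and $t^+$ for the endpoints of an edge $t$. If $\Lambda$ is finitely generated, then the subtree spanned by finitely many orbits of vertices is cocompact.

Two sets of vertices are \textit{nested} if one of them or its complement is disjoint from the other or its complement.

\begin{thm}[{\cite[Theorem II.2.20]{DD}}]\label{DD}
For every graph $G$ and $n\geq1$, there is an $\textup{Aut}(G)$-invariant family $\mathcal{C}$ of pairwise nested cuts, closed under complementation, such that:
\begin{enumerate}
    \item For every $C\in\mathcal{C}$, the set $\delta C$ is a bond with at most $n$ edges.
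    \item Every cut $A$ with $|\delta A|\leq n$ belongs to the Boolean algebra generated by $\mathcal{C}$.
\end{enumerate}
\end{thm}

\begin{lem}\label{structure}
Let $G$ be a Cayley graph of a group $\Lambda$ and $A$ a cut of $G$. Then there exist a cocompact $\Lambda$-tree $T$ with finite edge stabilizers and a vertex $v\in VT$ such that the sets
\begin{equation*}
    c_t=\{\{g,g'\}\in EG\mid t\textup{ lies on }[gv,g'v]\}\qquad(t\in ET)
\end{equation*}
are finite, and $\delta A$ is a sum of finitely many of them.
\end{lem}

\begin{proof}
Take $\mathcal{C}$ as in Theorem \ref{DD} for $n=|\delta A|$. Each edge lies in only finitely many bonds with at most $n$ edges \cite[Proposition 4.1]{TW}, so any two vertices are separated by only finitely many members of $\mathcal{C}$. Thus $\mathcal{C}$ is a treeset in the sense of \cite[section 3.1]{Ish}. Its structure tree $T$ comes with an action of $\Lambda$ and an equivariant map $g\in\Lambda\mapsto gv\in VT$, under which the half-trees pull back exactly to the members of $\mathcal{C}$. Hence the sets $c_t$ are the sets $\delta C$ with $C\in\mathcal{C}$. This remains true after subdividing $T$ to remove inversions. Since each $c_t$ is finite and non-empty, the edge stabilizers are finite. Moreover, every edge of $T$ lies on a translate of $[v,sv]$ for some generator $s$, so $T$ is cocompact.

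By nestedness, the intersection of $C,D\in\mathcal{C}$ is one of $\varnothing$, $C$, $D$ and $VG+C+D$. Thus the additive span of $\mathcal{C}$, which contains $VG$, is a Boolean algebra. It contains $A$, and the lemma follows by applying $\delta$.
\end{proof}

\begin{dfn}
Let $T$ and $T'$ be $\Lambda$-trees. We say that $T$ \textit{dominates} $T'$ if there is an equivariant map $VT\to VT'$, or equivalently, if every vertex stabilizer of $T$ fixes a vertex of $T'$. We say that $T$ is a \textit{refinement} of $T'$ if $T'$ is obtained from $T$ by collapsing an invariant set of edges.
\end{dfn}

Domination is transitive, and a refinement of $T'$ dominates $T'$. We use the accessibility of finitely presented groups \cite{Dun1} in the following form.

\begin{thm}[{\cite[Proposition 2.17]{GL}}]\label{access}
Let $\Lambda$ be a finitely presented group, and let $T_1,T_2,\ldots$ be $\Lambda$-trees such that $T_{j+1}$ is a refinement of $T_j$ for every $j$. Then there exists a cocompact $\Lambda$-tree $U$ with finitely generated vertex and edge stabilizers such that, for all sufficiently large $j$, the tree $U$ dominates $T_j$ and every edge stabilizer of $U$ fixes an edge of $T_j$.
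\end{thm}

\begin{rmk}
The trees in \cite{GL} are minimal, which causes no loss of generality here. If $\Lambda$ fixes a vertex in every $T_j$, then take $U$ to be a point. Otherwise, for large $j$ the minimal subtree of $T_{j+1}$ is a refinement of that of $T_j$.
\end{rmk}

\subsection{Von Neumann dimension}

Let $\Gamma$ be a countable group. By a \textit{Hilbert $\Gamma$-module} we mean a unitary representation isomorphic to a closed invariant subspace of $\ell^2(\Gamma)^n$ for some finite $n$. Its von Neumann dimension $\dim_\Gamma$ is a non-negative real number with the following properties \cite[section 1.1]{Luc}:
\begin{enumerate}
    \item[(D1)] It is additive on direct sums, and $\dim_\Gamma\ell^2(\Gamma/K)=1/|K|$ for a finite subgroup $K$.
    \item[(D2)] If $\Phi:U\to V$ is bounded and equivariant, then $\dim_\Gamma U=\dim_\Gamma\ker\Phi+\dim_\Gamma\overline{\textup{im}\,\Phi}$.
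    \item[(D3)] If $U\subsetneq V$, then $\dim_\Gamma U<\dim_\Gamma V$.
\end{enumerate}

\section{Local cuts}\label{sloc}

\subsection{Counting bonds}

In this subsection, let $G$ be a graph with $\kappa(G)<\infty$, and set $\lambda=\exp\kappa(G)\geq1$.

We explore a bond one edge at a time. If $c$ is the part found so far, then another edge of the bond lies on a closed walk of length $\rho(c)$ that depends only on $c$. The point of the next lemma is that $\rho(c)$ is rarely large.

\begin{lem}\label{count}
For every $e\in EG$ and $n\geq1$, there is a family $\mathcal{P}_n(e)$ of $n$-element subsets of $EG$ such that:
\begin{enumerate}
    \item $|\mathcal{P}_n(e)|\leq\lambda^n$.
    \item Every member of $\mathcal{P}_n(e)$ lies in a connected subgraph with at most $1+\lambda^n$ edges.
    \item Every bond which contains $e$ and has at least $n$ edges contains a member of $\mathcal{P}_n(e)$.
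\end{enumerate}
\end{lem}

\begin{proof}
For every finite $c\subset EG$ with $\rho(c)<\infty$, fix a closed walk $\gamma(c)$ of length $\rho(c)$ with $\langle c,\gamma(c)\rangle=1$. For a sequence $(e_1,\ldots,e_n)$ of distinct edges, write $c_i=\{e_1,\ldots,e_i\}$. Call the sequence \textit{admissible} if $e_1=e$, and for every $1\leq i<n$ we have $\rho(c_i)<\infty$ and $e_{i+1}$ lies on $\gamma(c_i)$. Its \textit{cost} is $\prod_{i=1}^{n-1}\rho(c_i)$. Let $\mathcal{P}_n(e)$ consist of the sets $c_n$ arising from admissible sequences of length $n$ and cost at most $\lambda^n$.

(i) An admissible sequence of length $i$ has at most $\rho(c_i)$ admissible extensions of length $i+1$, and none if $\rho(c_i)=\infty$. By induction, the reciprocals of the costs of the admissible sequences of length $n$ have sum at most $1$. Hence at most $\lambda^n$ of them have cost at most $\lambda^n$.

(ii) The walk $\gamma(c_i)$ contains both an edge of $c_i$ and the edge $e_{i+1}$. Thus the union of $e$ and $\gamma(c_1),\ldots,\gamma(c_{n-1})$ is connected and contains $c_n$. Since $\rho(c_i)\geq2$, its number of edges is at most
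\begin{equation*}
    1+\sum_{i=1}^{n-1}\rho(c_i)\leq1+\prod_{i=1}^{n-1}\rho(c_i)\leq1+\lambda^n.
\end{equation*}

(iii) Let $W$ be such a bond. By minimality, every non-empty proper subset $c$ of $W$ has $\rho(c)<\infty$. Suppose that $(e_1,\ldots,e_i)$ is an admissible sequence in $W$ with $i<n$. Then $\gamma(c_i)$ is defined, and $\langle W,\gamma(c_i)\rangle=0$ while $\langle c_i,\gamma(c_i)\rangle=1$. Hence $\gamma(c_i)$ contains an edge of $W\setminus c_i$. In this way we obtain an admissible sequence $(e_1,\ldots,e_n)$ in $W$.

It remains to bound its cost. Set $c_0=\varnothing$, so that $\rho(c_0)=\infty$, and fix $r\geq1$. Suppose that $0\leq i<j<n$ and $\rho(c_i),\rho(c_j)>r$. Then $c_i+c_j$ is a non-empty proper subset of $W$, and it is an $r$-local cut by \eqref{ultra}. Therefore $j-i\geq k_G(r)$. Since this applies also to $i=0$, we get
\begin{equation*}
    |\{1\leq i<n\mid\rho(c_i)>r\}|\leq\frac{n}{k_G(r)}.
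\end{equation*}
Using $\log m=\sum_{1\leq r<m}\log(1+1/r)$, we conclude that
\begin{equation*}
    \sum_{i=1}^{n-1}\log\rho(c_i)=\sum_{r=1}^\infty\log(1+1/r)\cdot|\{1\leq i<n\mid\rho(c_i)>r\}|\leq n\kappa(G).
\end{equation*}
Thus $c_n\in\mathcal{P}_n(e)$.
\end{proof}

A set of edges is said to be \textit{closed} if all its edges are closed.

\begin{prop}\label{peierls}
Let $0<\varepsilon<\lambda^{-2}$. Then every $\varepsilon$-sparse percolation on $G$ almost surely has the following properties:
\begin{enumerate}
    \item Any two distinct clusters are separated by a finite closed bond.
    \item If $G$ is one-ended and contains a quasi-geodesic, then there is exactly one infinite cluster.
\end{enumerate}
\end{prop}

\begin{proof}
(i) If an edge $e$ lies in an infinite closed bond, then for every $n$ some member of $\mathcal{P}_n(e)$ is closed. For a given $n$ the latter event has probability at most $(\lambda\varepsilon)^n$, which tends to $0$. As $EG$ is countable, almost surely every closed bond is finite.

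Let $C$ and $C'$ be distinct clusters, and let $A$ be the component of $G-C$ containing $C'$. Every component of $G-C$ is adjacent to $C$, so the complement of $A$ is connected. Hence $\delta A$ is a bond separating $C$ from $C'$. It is contained in $\delta C$, so it is closed, and therefore finite.

(ii) By (i) and one-endedness, there is at most one infinite cluster. To show existence, let $(x_i)_{i\in\mathbb{Z}}$ be a quasi-geodesic with constant $l$. Let $\mathcal{B}$ be the set of bonds $\delta A$ with $A$ finite and $x_0\in A$. Suppose that $W\in\mathcal{B}$ has $n$ edges. Both halves of the quasi-geodesic leave every finite set, so $W$ contains edges $\{x_{i-1},x_i\}$ and $\{x_j,x_{j+1}\}$ with $i\leq0\leq j$. By Lemma \ref{count}, we have $W\in\mathcal{P}_n(\{x_j,x_{j+1}\})$ and
\begin{equation*}
    j/l-l\leq d_G(x_i,x_j)\leq1+\lambda^n.
\end{equation*}
Hence $\mathcal{B}$ has at most $(l(l+1+\lambda^n)+1)\lambda^n$ members with $n$ edges. Since $\lambda^2\varepsilon<1$, the Borel--Cantelli lemma shows that almost surely only finitely many members of $\mathcal{B}$ are closed.

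Suppose that all clusters are finite. For $m\geq0$, the union $C_m$ of the clusters meeting the ball of radius $m$ around $x_0$ is finite and connected. Let $A_m$ be the complement of the unique infinite component of $G-C_m$. Then $A_m$ is finite and connected, and $\delta A_m\subset\delta C_m$ is a closed member of $\mathcal{B}$. The sets $A_m$ have unbounded size, and a set containing $x_0$ is determined by its coboundary. So infinitely many members of $\mathcal{B}$ are closed, which has probability zero.
\end{proof}

\subsection{Quasi-isometries}

\begin{lem}\label{qi}
Let $G$ and $G'$ be quasi-isometric graphs with bounded degrees. If $\kappa(G)<\infty$, then $\kappa(G')<\infty$.
\end{lem}

\begin{proof}
Let $f:VG\to VG'$ be a quasi-isometry and $f'$ a quasi-isometric inverse. For each edge $e=\{x,y\}$ of $G$, fix a shortest path $f(e)$ between $f(x)$ and $f(y)$, and do the same for $f'$. Then $f$ and $f'$ send walks to walks. For $x\in VG'$, fix a shortest path $\alpha_x$ from $x$ to $ff'(x)$. There is an integer $l\geq1$ such that:
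\begin{itemize}
    \item Every path $f(e)$ has length at most $l$, and every edge of $G'$ lies on $f(e)$ for at most $l$ edges $e$.
    \item For every edge $e'=\{x,y\}$ of $G'$, the closed walk $\sigma_{e'}$ formed by $e'$, $\alpha_y$, $ff'(e')$ and $\alpha_x$ has length at most $l$.
\end{itemize}
Let $r\geq1$, let $c$ be an $lr$-local cut of $G'$, and set $f^*c=\{e\in EG\mid\langle c,f(e)\rangle=1\}$. Then $|f^*c|\leq l|c|$, and $\langle f^*c,\gamma\rangle=\langle c,f(\gamma)\rangle$ for every walk $\gamma$. In particular, $\rho(f^*c)>r$. Take a closed walk $\gamma'$ with $\langle c,\gamma'\rangle=1$. Summing the equalities $\langle c,\sigma_{e'}\rangle=0$ over the steps $e'$ of $\gamma'$ gives
\begin{equation*}
    \langle f^*c,f'(\gamma')\rangle=\langle c,ff'(\gamma')\rangle=\langle c,\gamma'\rangle=1.
\end{equation*}
Thus $f^*c$ is an $r$-local cut, and $k_G(r)\leq lk_{G'}(lr)$. We group the terms of $\kappa(G')$ according to the intervals $[1,l)$ and $[lr,l(r+1))$, and obtain $\kappa(G')\leq\log l+l\kappa(G)$.
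\end{proof}

\subsection{Lifting local cuts}

Let $G$ be a graph, and write $k=k_G$.

\begin{lem}\label{gap}
Let $s\geq2$ be an integer with $k(s)<\infty$, and set $r=4sk(s)$. If $k(r)<2k(s)$, then $G_r$ has a new cut.
\end{lem}

\begin{proof}
Let $c$ be an $r$-local cut with $|c|=k(r)$. No non-empty subset of $c$ is a coboundary, since its removal would leave a smaller $r$-local cut.

We first bound the diameter of $c$. Consider the equivalence relation on $c$ generated by the pairs of edges that lie on a common closed walk of length at most $s$. Such a walk meets at most one class, so every class $c'$ satisfies $\rho(c')>s$. As $c'$ is not a coboundary, it is an $s$-local cut, and $|c'|\geq k(s)$. Since $|c|<2k(s)$, there is only one class. Fix an endpoint $o$ of an edge of $c$. It follows that for every $e\in c$, there is a walk $\alpha_e$ starting at $o$, with last step $e$, of length at most
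\begin{equation*}
    (|c|-1)s/2+1\leq|c|s/2\leq r/4.
\end{equation*}

For $x\in\pi^{-1}(o)$, let $c^x\subset EG_r$ be the set of the last steps of the lifts of the walks $\alpha_e$ starting at $x$. Then $\pi$ maps $c^x$ bijectively onto $c$, the set $c^x$ lies in the ball of radius $r/4$ around $x$, and $\pi^{-1}(c)=\bigcup_xc^x$.

Fix $x\in\pi^{-1}(o)$, and let $\gamma$ be a closed walk in $G_r$ of length at most $r$ which contains an edge of $c^x$. If it also contains an edge of $c^y$, then
\begin{equation*}
    d_{G_r}(x,y)\leq r/4+r/2+r/4=r,
\end{equation*}
and so $x=y$ by (C1). Hence
\begin{equation*}
    \langle c^x,\gamma\rangle=\langle\pi^{-1}(c),\gamma\rangle=\langle c,\pi(\gamma)\rangle=0.
\end{equation*}
This shows that $\rho(c^x)>r$. By (C2), we have $c^x=\delta A$ for some cut $A$ of $G_r$. The cut $A$ is new because $\pi_*\delta A=c$.
\end{proof}

\begin{prop}\label{lifting}
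Let $r_0\geq2$ be an integer. If $G_r$ has no new cut for any $r\geq r_0$, then $\kappa(G)\leq\log(64r_0)$.
\end{prop}

\begin{proof}
Set $s_0=r_0$, and set $s_{j+1}=4s_jk(s_j)$ as long as $k(s_j)<\infty$. By Lemma \ref{gap}, we have $k(s_{j+1})\geq2k(s_j)$, and so $k(s_j)\geq2^j$. The terms of $\kappa(G)$ with $r<s_0$ have sum at most $\log r_0$. Those with $s_j\leq r<s_{j+1}$ have sum at most
\begin{equation*}
    \frac{\log(s_{j+1}/s_j)}{k(s_j)}=\frac{\log(4k(s_j))}{k(s_j)}\leq\frac{(j+2)\log2}{2^j},
\end{equation*}
since $\log(4x)/x$ is decreasing for $x\geq1$. If $k(s_j)=\infty$ for some $j$, then the terms with $r\geq s_j$ vanish. The proposition follows from $\sum_{j\geq0}(j+2)2^{-j}=6$.
\end{proof}

\section{Splittings and their modules}\label{sspl}

In this section, let $\Gamma$ be a finitely generated group and $G$ its Cayley graph with respect to a generating set $S$. Our aim is Proposition \ref{nonew}, which verifies the hypothesis of Proposition \ref{lifting}.

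\begin{nta}
Let $F$ be the free group whose basis is the set $S$, let $q:F\to\Gamma$ be the natural map, and set $N=\ker q$. For $r\geq2$, let $N_r$ be the normal closure in $F$ of the words $s_1\cdots s_m\in N$ with $s_i\in S$ and $m\leq r$. Set $\Gamma_r=F/N_r$.
\end{nta}

The groups $N_r$ increase to $N$, and each $\Gamma_r$ is finitely presented. The Cayley graph of $\Gamma_2$ with respect to $S$ is the universal cover of $G$, and that of $\Gamma_r$ is $G_r$. The deck group of $\pi:G_r\to G$ is $N/N_r$.

\subsection{Non-separating edges}

For a vertex or an edge $z$ of an $F$-tree, let $F_z$ be its stabilizer and set $K_z=q(F_z)\leq\Gamma$.

\begin{dfn}
A \textit{splitting} is a cocompact $F$-tree such that $K_t$ is finite for every edge $t$. It is an $r$-\textit{splitting} if $N_r$ acts trivially on it. For $b\in\{1,2,\ldots,\infty\}$, an $(r,b)$-\textit{splitting} is an $r$-splitting with $|K_t|\leq b$ for every edge $t$.
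\end{dfn}

We also regard $r$-splittings as $\Gamma_r$-trees. Their edge stabilizers in $\Gamma_r$ may be infinite. Note that an $(r',b)$-splitting is an $(r,b)$-splitting whenever $r'\geq r$.

Let $t$ be an edge of a splitting $T$. For $x,y\in VT$, let $\beta_t(x,y)\in\mathbb{Z}/2\mathbb{Z}$ be the parity of the number of edges of $[x,y]$ in the orbit $Nt$. The function $\beta_t$ is symmetric and $N$-invariant, and it satisfies $\beta_t(x,z)=\beta_t(x,y)+\beta_t(y,z)$. Therefore, for $w\in N$, the value
\begin{equation*}
    \theta_t(w)=\beta_t(x,wx)
\end{equation*}
does not depend on $x$.

\begin{dfn}
The edge $t$ is \textit{non-separating} if $\theta_t(w)=1$ for some $w\in N$.
\end{dfn}

This means that the image of $t$ lies on a cycle of the graph $N\backslash T$. Since $\theta_{gt}(w)=\theta_t(g^{-1}wg)$, the set of non-separating edges is $F$-invariant.

\begin{lem}\label{newsplit}
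If $G_r$ has a new cut, then some $r$-splitting has a non-separating edge.
\end{lem}

\begin{proof}
Apply Lemma \ref{structure} to $\Gamma_r$ and a new cut $A$. The resulting tree $T$ is an $r$-splitting. Since $\pi_*\delta A$ is not a coboundary, there are an edge $t$ of $T$ and a closed walk $\gamma$ in $G$ with $\langle\pi_*c_t,\gamma\rangle=1$. Let $\widetilde\gamma$ be a lift of $\gamma$. It runs from some $g\in\Gamma_r$ to $wg$ with $w\in N$. Set $M=N/N_r$, and let $M_t$ be the stabilizer of $t$ in $M$, which is finite. The group $M$ acts simply transitively on the lifts of each edge of $G$. Moreover, for $m\in M$, we have $\langle c_t,m\widetilde\gamma\rangle=1$ if and only if $m^{-1}t$ lies on $[gv,wgv]$. Hence
\begin{equation*}
    1=\langle\pi_*c_t,\gamma\rangle=\sum_{m\in M}\langle c_t,m\widetilde\gamma\rangle=|M_t|\,\theta_t(w)
\end{equation*}
in $\mathbb{Z}/2\mathbb{Z}$, and $t$ is non-separating.
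\end{proof}

\begin{lem}\label{parent}
Suppose that a splitting $T$ dominates a splitting $T'$. Then for every non-separating edge $t'$ of $T'$, there exists a non-separating edge $t$ of $T$ with $F_t\leq F_{t'}$.
\end{lem}

\begin{proof}
Let $f:VT\to VT'$ be equivariant, and take $w\in N$ with $\theta_{t'}(w)=1$ and $x\in VT$. We expand $\beta_{t'}(f(x),f(wx))$ along the edges of $[x,wx]$ and collect the terms in each $N$-orbit. This gives
\begin{equation*}
    1=\beta_{t'}(f(x),f(wx))=\sum_{Nt\in N\backslash ET}\theta_t(w)\,\beta_{t'}(f(t^-),f(t^+)).
\end{equation*}
So there is a non-separating edge $t$ such that $[f(t^-),f(t^+)]$ contains an edge of $Nt'$. After translating $t$ by an element of $N$, this geodesic contains $t'$. The group $F_t$ fixes its endpoints, and hence fixes $t'$.
\end{proof}

\subsection{Dominating splittings}

\begin{dfn}
A splitting $T$ is \textit{tame} if there exists $r'$ such that $F_t\cap N\leq N_{r'}$ for every edge $t$ of $T$.
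\end{dfn}

\begin{lem}\label{tame}
Every $(r,b)$-splitting is dominated by a tame $(r,b)$-splitting.
\end{lem}

\begin{proof}
Apply Theorem \ref{access} to $\Gamma_r$ and a constant sequence. We obtain a dominating $(r,b)$-splitting such that $F_t/N_r$ is finitely generated for every edge $t$. The subgroup $(F_t\cap N)/N_r$ has finite index $|K_t|$, so it is finitely generated as well. Hence $F_t\cap N\leq N_{r'}$ for some $r'$. Since $N_{r'}$ is normal and there are finitely many orbits of edges, one $r'$ works for all $t$.
\end{proof}

The following is a form of the standard refinement construction (cf.\ \cite[Proposition 2.2]{GL}).

\begin{lem}\label{refine}
For every tame $(r,b)$-splitting $T$, there exists $r'\geq r$ with the following property: every tame $(r',b)$-splitting $T'$ is dominated by a tame $(r,b)$-splitting which is a refinement of $T$.
\end{lem}

\begin{proof}
Take $r'\geq r$ so that $F_t\cap N\leq N_{r'}$ for all $t\in ET$, and let $T'$ be a tame $(r',b)$-splitting. Each $F_t$ acts on $T'$ through the finite group $K_t$, and so fixes a vertex. Hence there is an equivariant map $a:ET\to VT'$. Take a copy $\{x\}\times T'$ of $T'$ for each $x\in VT$, and for each $t\in ET$ join $(t^-,a(t))$ to $(t^+,a(t))$ by an edge $\widehat t$. The result is an $F$-tree under the diagonal action, and $N_r$ acts trivially on it. Let $\widehat T$ be the subtree spanned by one orbit of vertices and all the edges $\widehat t$. It is cocompact.

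The first projection shows that $\widehat T$ is a refinement of $T$, and the second shows that it dominates $T'$. Every edge stabilizer of $\widehat T$ fixes an edge of $T$ or of $T'$. Thus $\widehat T$ is a tame $(r,b)$-splitting.
\end{proof}

The next proof is modeled on the construction of JSJ decompositions in \cite{GL}.

\begin{prop}\label{dominate}
For every $b\in\{1,2,\ldots,\infty\}$, there exist integers $2\leq r_1<r_2<\cdots$ and $(r_j,b)$-splittings $T_j$ such that $T_j$ dominates every $(r_{j+1},b)$-splitting.
\end{prop}

\begin{proof}
It suffices to show that for each $r\geq2$, there is an $(r,b)$-splitting which dominates all $(r',b)$-splittings for some $r'$. Suppose that this fails for some $r$.

Let $\mathcal{U}$ be the class of $(r,b)$-splittings whose vertex stabilizers in $\Gamma_r$ are finitely generated. It contains the one-point tree. The trees dominated by a member of $\mathcal{U}$ are determined by a finite list of finitely generated subgroups of $\Gamma_r$, and there are only countably many such lists. Hence there are $U_1,U_2,\ldots\in\mathcal{U}$ such that every member of $\mathcal{U}$ dominates exactly the same trees as some $U_i$.

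We construct tame $(r,b)$-splittings $R_0,R_1,\ldots$ such that for $i\geq1$, the tree $R_i$ is a refinement of $R_{i-1}$ and is not dominated by $U_i$. Let $R_0$ be a point. Given $R_{i-1}$, take $r'$ as in Lemma \ref{refine}. By assumption, some $(r',b)$-splitting $T'$ is not dominated by $U_i$. By Lemma \ref{tame} and the transitivity of domination, we may assume that $T'$ is tame. Let $R_i$ be the refinement of $R_{i-1}$ given by Lemma \ref{refine}. It dominates $T'$, so it is not dominated by $U_i$.

Now apply Theorem \ref{access} to $\Gamma_r$ and the sequence $(R_i)$. The resulting tree belongs to $\mathcal{U}$. It dominates $R_i$ for all large $i$, and hence for all $i$. Thus some $U_i$ dominates $R_i$, which is a contradiction.
\end{proof}

\subsection{The module of a splitting}

\begin{nta}
For a non-empty $F$-set $\Omega$, let $D(\Omega)$ be the space of functions $h:\Omega\to\mathbb{C}$ such that for all $x,y\in\Omega$, the function
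\begin{equation*}
    g\in F\mapsto h(gx)-h(gy)
\end{equation*}
factors through $\Gamma$ and belongs to $\ell^2(\Gamma)$. The class of $h$ modulo the constant functions is denoted by $[h]\in D(\Omega)/\mathbb{C}$.
\end{nta}

The group $F$ acts on $D(\Omega)$ by left translation, and $N$ acts trivially on $D(\Omega)/\mathbb{C}$. For a splitting $T$, sending $[h]$ to the function $Nt\mapsto h(t^+)-h(t^-)$ gives a $\Gamma$-equivariant linear bijection
\begin{equation}\label{identify}
    D(VT)/\mathbb{C}\simeq\ell^2(N\backslash ET)=\bigoplus_{t\in F\backslash ET}\ell^2(\Gamma/K_t),
\end{equation}
where the sum is over representatives of the orbits. Indeed, every function on the oriented edges of a tree is the gradient of a function on the vertices, unique up to a constant. The two summability conditions agree because $T$ is cocompact and the groups $K_t$ are finite. We use \eqref{identify} to regard $D(VT)/\mathbb{C}$ as a Hilbert $\Gamma$-module. The Cayley tree of $F$ is a splitting, so in particular
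\begin{equation*}
    \mathcal{H}:=D(F)/\mathbb{C}\simeq\ell^2(\Gamma)^S.
\end{equation*}

\begin{dfn}
Let $T$ be a splitting and $v\in VT$. Define
\begin{equation*}
    \Phi_T:\ell^2(\Gamma)\oplus D(VT)/\mathbb{C}\to\mathcal{H},\qquad(u,[h])\mapsto[g\mapsto u(q(g))+h(gv)],
\end{equation*}
and let $L(T)$ be the closure of the image of $\Phi_T$.
\end{dfn}

The map $\Phi_T$ is equivariant. It is bounded, since for $s\in S$ the function $g\mapsto h(gsv)-h(gv)$ is a fixed finite sum of functions $g\mapsto\pm(h(gt^+)-h(gt^-))$, each of which has norm at most $|K_t|^{1/2}\|[h]\|$ in $\ell^2(\Gamma)$. Its image does not depend on $v$, since a change of $v$ can be absorbed in $u$. One may think of $L(T)$ as the closed module generated by the finite sets of vertices and the half-trees of $T$, after they are pushed down to $\Gamma$.

\begin{lem}\label{monotone}
If a splitting $T$ dominates a splitting $T'$, then $L(T')\subset L(T)$.
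\end{lem}

\begin{proof}
Let $f:VT\to VT'$ be equivariant, and use $v$ and $f(v)$ as base vertices. For $h\in D(VT')$, we have $h\circ f\in D(VT)$ and $\Phi_{T'}(u,[h])=\Phi_T(u,[h\circ f])$.
\end{proof}

\begin{lem}\label{dimension}
For every splitting $T$, we have
\begin{equation}\label{euler}
    \dim_\Gamma L(T)=1+\sum_{t\in F\backslash ET}\frac1{|K_t|}-\sum_{x\in F\backslash VT}\frac1{|K_x|}.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal{K}\subset D(VT)$ be the space of functions $h$ such that for every $x\in VT$, the function $g\mapsto h(gx)$ factors through $\Gamma$ and belongs to $\ell^2(\Gamma)$. Such a function vanishes on the orbit of $x$ if $K_x$ is infinite. Thus $\mathcal{K}$ is the direct sum of the modules $\ell^2(\Gamma/K_x)$ over the $x\in F\backslash VT$ with $K_x$ finite.

The map $h\mapsto(-h(\,\cdot\,v),[h])$ from $\mathcal{K}$ to $\ker\Phi_T$ is bounded, equivariant and injective. To see that it is surjective, let $(u,[h])\in\ker\Phi_T$. After adding a constant to $h$, we have $h(gv)=-u(q(g))$ for all $g\in F$. Then $h\in\mathcal{K}$, because $h(gx)=h(gv)+(h(gx)-h(gv))$ for every $x$. Now \eqref{euler} follows from \eqref{identify}, (D1) and (D2).
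\end{proof}

\begin{lem}\label{dcc}
Let $b<\infty$, and let $T_1,T_2,\ldots$ be splittings all of whose edges satisfy $|K_t|\leq b$. If $L(T_1)\supset L(T_2)\supset\cdots$, then this sequence is eventually constant.
\end{lem}

\begin{proof}
Let $T$ be one of the $T_j$. Give each vertex and edge $z$ of the finite graph $F\backslash T$ the weight $n_z=|K_z|$. The weight of an edge divides the weights of its endpoints, with the convention that every integer divides $\infty$. If an edge $t$ has distinct endpoints $x,y$ and $n_t=n_x$, then contract it and give the new vertex the weight $n_y$. This preserves the divisibility property and the right-hand side of \eqref{euler}. After finitely many contractions, we have $n_x\geq2n_t$ whenever $x$ is an endpoint of an edge $t$ which is not a loop.

Let $m$ be the number of remaining edges. Using a rooted spanning tree, assign to each vertex other than the root the first edge on its path to the root. This assignment is injective, and the term of the root in \eqref{euler} is at least $-1$. Hence
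\begin{equation*}
    |S|\geq\dim_\Gamma L(T)\geq\sum_t\frac1{2n_t}\geq\frac m{2b}.
\end{equation*}
So at most $2b|S|$ edges and $2b|S|+1$ vertices remain. It follows that $\dim_\Gamma L(T)$ is a sum of $4b|S|+2$ elements of the set
\begin{equation*}
    \{-1,-1/2,-1/3,\ldots\}\cup\{0\}\cup\{1/b,1/(b-1),\ldots,1\}.
\end{equation*}
Every sequence in this set has a non-decreasing subsequence. By passing to a subsequence once for each summand, we see that such sums cannot form an infinite strictly decreasing sequence. The lemma now follows from (D3).
\end{proof}

\begin{prop}\label{large}
For every $b<\infty$, there exists $r$ such that every non-separating edge $t$ of every $r$-splitting satisfies $|K_t|>b$.
\end{prop}

\begin{proof}
Take $(r_j)$ and $(T_j)$ as in Proposition \ref{dominate}. By Lemmas \ref{monotone} and \ref{dcc}, there exist $j_0$ and a module $L$ such that $L(T_j)=L$ for all $j\geq j_0$.

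For $w\in N$, the functional $\textup{ev}_w:[h]\in\mathcal{H}\mapsto h(w)-h(1)$ is a finite signed sum of coordinates, so it is continuous. For every splitting $T$, we have
\begin{equation}\label{evaluate}
    \textup{ev}_w(\Phi_T(u,[h]))=h(wv)-h(v).
\end{equation}
Each $w\in N$ acts trivially on $T_j$ for large $j$. Therefore $\textup{ev}_w$ vanishes on $L$ for every $w\in N$.

Set $r=r_{j_0+1}$, and let $t$ be an edge of an $r$-splitting $T$ with $|K_t|\leq b$. Collapsing all edges outside $Ft$ changes neither $K_t$ nor $\theta_t$, so we may assume that $T$ is an $(r,b)$-splitting. Then $T_{j_0}$ dominates $T$, and $L(T)\subset L$ by Lemma \ref{monotone}. Let $[h]$ correspond under \eqref{identify} to the indicator function of the point $Nt$. For $w\in N$, the number $h(wv)-h(v)$ is an integer congruent to $\theta_t(w)$ modulo $2$, and it is zero by \eqref{evaluate}. Hence $\theta_t=0$.
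\end{proof}

\subsection{Chains of finite subgroups}

\begin{prop}\label{nonew}
If $G_r$ has a new cut for infinitely many $r$, then $\Gamma$ has an infinite locally finite subgroup.
\end{prop}

\begin{proof}
By Lemma \ref{newsplit}, for every $r$ there is an $r$-splitting with a non-separating edge. Take $(r_j)$ and $(T_j)$ as in Proposition \ref{dominate} for $b=\infty$. Let $O_j$ be the set of $F$-orbits of non-separating edges of $T_j$. It is finite, and it is non-empty by Lemma \ref{parent}.

Since $T_j$ dominates $T_{j+1}$, the same lemma gives a map $p_j:O_{j+1}\to O_j$ such that for every $o\in O_{j+1}$, there are $t\in p_j(o)$ and $t'\in o$ with $F_t\leq F_{t'}$. By K\"onig's lemma, there are $o_j\in O_j$ with $p_j(o_{j+1})=o_j$ for all $j$. Translating the pairs $(t,t')$ by elements of $F$, we can successively choose $t_j\in o_j$ so that $F_{t_j}\leq F_{t_{j+1}}$. Then
\begin{equation*}
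    K_{t_1}\leq K_{t_2}\leq\cdots
\end{equation*}
is a chain of finite subgroups of $\Gamma$. Their orders tend to infinity by Proposition \ref{large}, so their union is infinite and locally finite.
\end{proof}

\section{Proof of the theorems}\label{sproof}

\subsection{Proof of Theorem \ref{thmA}}

\begin{thm}\label{main1}
Let $\Gamma$ be a finitely generated group with no infinite locally finite subgroup, and let $G$ be a connected graph with bounded degrees which is quasi-isometric to $\Gamma$. Then there exists $\varepsilon>0$ such that every $\varepsilon$-sparse percolation on $G$ almost surely has the following properties:
\begin{enumerate}
    \item Any two distinct clusters are separated in $G$ by a finite set of closed edges.
    \item If $\Gamma$ is one-ended, then there is exactly one infinite cluster.
\end{enumerate}
In particular, if $\Gamma$ is one-ended, then $p_u(G)<1$ for both bond and site percolation.
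\end{thm}

\begin{proof}
Let $H$ be a Cayley graph of $\Gamma$. By Proposition \ref{nonew}, the local cover $H_r$ has no new cut for all large $r$. Hence $\kappa(H)<\infty$ by Proposition \ref{lifting}, and $\kappa(G)<\infty$ by Lemma \ref{qi}. Take $0<\varepsilon<\exp(-2\kappa(G))$. Then (i) follows from Proposition \ref{peierls} (i).

Suppose that $\Gamma$ is one-ended. Then $G$ is one-ended as well. The graph $H$ is infinite and transitive, so it contains a bi-infinite geodesic. We map its vertices to $G$ by a quasi-isometry and join consecutive images by shortest paths. This produces a quasi-geodesic in $G$, and (ii) follows from Proposition \ref{peierls} (ii). Finally, by Example \ref{bernoulli}, Bernoulli bond and site percolation are $\varepsilon$-sparse for all $p$ sufficiently close to $1$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

\begin{thm}\label{main2}
Let $G$ be a one-ended quasi-transitive graph such that $G_r$ is one-ended for all sufficiently large $r$. Then there exists $\varepsilon>0$ such that every $\varepsilon$-sparse percolation on $G$ almost surely has exactly one infinite cluster. In particular, $p_u(G)<1$ for both bond and site percolation.
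\end{thm}

\begin{proof}
By Remark \ref{newinfinite}, the graph $G_r$ has no new cut for all large $r$. Thus $\kappa(G)<\infty$ by Proposition \ref{lifting}. An infinite quasi-transitive graph has bounded degrees and contains a bi-infinite geodesic. So Proposition \ref{peierls} (ii) and Example \ref{bernoulli} apply.
\end{proof}

\begin{proof}[Proof of Corollary \ref{torsion}]
Let $G$ be the Cayley graph of $\Gamma$ with respect to $S$, and let $\Lambda\to\Gamma$ be a surjection from a finitely presented group with property (FA). Since $\Gamma$ is the direct limit of the groups $\Gamma_r$, this map lifts to some $\Gamma_r$. As $S$ is finite, the induced map $\Lambda\to\Gamma_r$ is surjective for all large $r$. Hence $\Gamma$ and these $\Gamma_r$ are infinite groups with property (FA). By Stallings' theorem \cite{Sta}, a finitely generated group with more than one end acts on a tree without inversions and without a fixed vertex. Thus $G$ and these $G_r$ are one-ended, and $p_u(G)<1$ by Theorem \ref{main2}.

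If $\Gamma$ is an infinite finitely generated torsion group, then for some $n\geq1$ it is a quotient of
\begin{equation*}
    \langle S\mid s^n,\ (ss')^n\ \ (s,s'\in S)\rangle.
\end{equation*}
This group has property (FA), since a finitely generated group acting on a tree fixes a vertex as soon as each generator and each product of two generators does \cite[section I.6.5]{Ser}.
\end{proof}

\end{document}
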